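\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,esint}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\be}{\mathbf e}
\newcommand{\bg}{\mathbf g}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\dd}{\mathsf d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title[Vector-valued helical maximal estimates]
{Sharp vector-valued helical maximal estimates in all dimensions}
\author{Claude}
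\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be the maximal operator over the dilates of a nondegenerate $C^n$ curve
in $\R^n$. For $p<\infty$ we prove that
\[
\Big\|\Big(\sum_j|Mf_j|^q\Big)^{1/q}\Big\|_{L^p(\R^n)}
\lesssim\Big\|\Big(\sum_j|f_j|^q\Big)^{1/q}\Big\|_{L^p(\R^n)}
\]
holds if and only if $q>n$ and $n<p<2q$. For smooth curves, the case $q=p$ is the
helical maximal theorem of Gan--Oh--Shin. We also determine, up to the endpoints,
the power weights for which $M$ is bounded. The proof uses neither decoupling nor
local smoothing.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge2$ and a curve $\gamma\in C^n([-1,1];\R^n)$ which is nondegenerate:
\begin{equation}
\det(\gamma'(s),\dots,\gamma^{(n)}(s))\ne0\qquad(-1\le s\le1).
\end{equation}
For a Borel function $f$ on $\R^n$, put
\begin{equation}
A_tf(x):=\int_{-1}^1f(x-t\gamma(s))\,ds,\qquad Mf(x):=\sup_{t>0}A_t|f|(x).
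\end{equation}

\begin{theorem}\label{thm:main}
Let $1\le p<\infty$ and $1\le q\le\infty$. The inequality
\begin{equation}\label{FS}
\|(Mf_j)_j\|_{L^p(\R^n;\ell^q)}\lesssim\|(f_j)_j\|_{L^p(\R^n;\ell^q)}
\end{equation}
holds if and only if $q>n$ and $n<p<2q$.
\end{theorem}

Gan--Oh--Shin~\cite{GOS} proved that $M$ is bounded on $L^p$ for $p>n$ when
$\gamma\in C^\infty$. This is the diagonal $q=p$. Theorem~\ref{thm:main} extends
their result to the exact range of $(p,q)$, and asks only for the $n$ derivatives
that appear in the definition of nondegeneracy. The method also gives a weighted
extension.

\begin{theorem}\label{thm:weights}
Let $n<p<\infty$. The operator $M$ is bounded on $L^p(\R^n,|x|^\alpha dx)$ if
$-1<\alpha<p-n$, and unbounded if $\alpha<-1$ or $\alpha>p-n$.
\end{theorem}

We do not decide the endpoints $\alpha=-1$ and $\alpha=p-n$.

\subsection{Previous results}

After Stein's work on spherical means~\cite{Stein}, the scalar theorem for smooth
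curves was proved by Bourgain~\cite{Bourgain} for $n=2$. For $n=3$,
Pramanik--Seeger~\cite{PS} treated large $p$, and the range $p>3$ is due to
Ko--Lee--Oh~\cite{KLO1} and Beltran--Guo--Hickman--Seeger~\cite{BGHS}. For
$n\ge4$ the range grew from $p>2n-2$ in~\cite{KLO2} to $p>2n-4$ in~\cite{GMO},
then slightly further in~\cite{OW}, and finally to $p>n$ in~\cite{GOS}. The last
proof relies on refined decoupling and on the wave envelope estimates
of~\cite{GMO}.

For the Hardy--Littlewood operator, \eqref{FS} is the inequality of
Fefferman--Stein~\cite{FeSt}. See~\cite{DK} for a version for spherical means.
When $q\ge p$, \eqref{FS} follows from the scalar bound by positivity, so the
problem lies in the range $q<p$. Some of this range is accessible through
$L^q\to L^p$ bounds for the local maximal operator, but the optimal such bounds
for $n=3$, due to Beltran--Duncan--Hickman~\cite{BDH}, never go beyond $p=3q/2$.
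For the circle one can reach the corner $(p,q)=(4,2)$ with Carbery's square
function estimate~\cite{Carbery}, so our main interest is in $n\ge3$. In $\R^3$,
the $q$-variation of $t\mapsto A_tf$ is subject to the additional restriction
$q\ge6p/(p+4)$, which comes from random signs~\cite{GS2}.
Theorem~\ref{thm:main} shows that this restriction does not affect \eqref{FS}.

Power weights for spherical means were studied by
Duoandikoetxea--Vega~\cite{DV}. For smooth curves in $\R^3$,
Ghosh--Shuin~\cite{GS1} proved Theorem~\ref{thm:weights} when $p\ge4$, and
obtained the range $6/p-5/2<\alpha<p-3$ when $3<p<4$.

\subsection{Ingredients of the proof}

The main task is the estimate at the corner $(p,q)=(2n,n)$ for averages thickened
by $\de$, with a loss $\de^{-\ka}$. We prove it for nonnegative functions by
studying a sequence of counterexamples.

\subsubsection{Branching functions}
We record how a counterexample is distributed among boxes adapted to the
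derivatives of the curve. In the limit this gives two Lipschitz submodular
functions of the side lengths of the box. One keeps track of the index $j$ and the
other forgets it. Limiting functions of this kind, together with submodularity and
a high--low inequality, were used for planar point--line configurations by
Cohen--Pohoata--Zakharov~\cite{CPZ}.

\subsubsection{Linear tangents}
We show that submodularity forces linear tangent functions at almost every point
of a certain two-dimensional edge of the domain. For a linear function, a planar
incidence bound of the type in~\cite{GSW,FR} can be applied to all pairs of
consecutive sides of a box, one after another. This takes the place of decoupling.

\subsubsection{Envelopes}
The overlap of the functions $f_j$ is controlled by a form of C\'ordoba's $L^2$
argument~\cite{Cordoba}, phrased with envelopes as in~\cite{GWZ,GMO}. Used
directly, that argument charges every enlargement of a box twice. We use it only
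to lengthen the box, and stop as soon as the direction is known accurately enough.
The remaining enlargements are charged once, and the saving gives $p<2q$.

\subsection{Organization of the paper}
Section~\ref{s:red} reduces both theorems to Theorem~\ref{thm:single}.
Section~\ref{s:pre} contains two $L^2$ lemmas and defines the branching functions.
Section~\ref{s:model} explains the exponents in a model case.
Sections~\ref{s:ineq} and~\ref{s:path} study the branching functions, and
Section~\ref{s:proof} proves Theorem~\ref{thm:single}. The necessary conditions
are in Appendix~\ref{s:nec}.

\subsection{Notations}
Implicit constants may depend on $\gamma$ and on fixed exponents, and $\fint$
denotes a mean value. Along a sequence $\de\to0$, we write $A\lessapprox B$ for
$A\le\de^{-o(1)}B$, and $A\approx B$ if also $B\lessapprox A$. For vectors of
exponents, $|b|$ is the sum of the entries, while $\le$ and the minimum $\wedge$
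are taken entrywise. We put $\ell_{r,u}:=(r+iu)_{i=0}^n$.

\section{Reduction to estimates at a single scale}\label{s:red}

For a measurable family $g=(g_s)_{s\in[-1,1]}$ of nonnegative functions on $\R^n$,
define
\[
\cN_\de g(x):=\sup_{1\le t\le2}\int_{-1}^1\fint_{B(x-t\gamma(s),\de)}g_s\ ds.
\]
A single function is regarded as a constant family.

\begin{theorem}\label{thm:single}
Let $\ka>0$ and $0<\de\le\sigma\le1$. For nonnegative $f_j$, $g_s$ and $f$,
\begin{align}
\Big\|\sum_j(\cN_\de f_j)^n\Big\|_{L^2(B(0,1))}
&\lesssim\de^{-\ka}\Big\|\sum_jf_j^n\Big\|_2,\label{A}\\
\int_{B(0,1)}(\cN_\de g)^{n+1}
&\lesssim\de^{-\ka}\int\|g_s\|_{n+1}^{n+1}\,ds,\label{B}\\
\int_{B(0,\sigma)}(\cN_\de f)^n&\lesssim\de^{-\ka}\sigma\|f\|_n^n.\label{C}
\end{align}
\end{theorem}

By locality and translation invariance, $B(0,1)$ can be replaced by $\R^n$ in
\eqref{A}, in \eqref{B}, and in \eqref{C} with $\sigma=1$. In the rest of this
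section we assume Theorem~\ref{thm:single}. By the usual approximation, it
suffices to bound $M$ on finite families of nonnegative functions in $C_c(\R^n)$.

Let $\Delta_l$ be smooth Littlewood--Paley projections to $|\xi|\sim2^l$, and let
$\widetilde\Delta_l$ be enlarged ones with $\widetilde\Delta_l\Delta_l=\Delta_l$.
Put
\[
M_kf:=\sup_{2^{-k}\le t\le2^{1-k}}|A_tf|,\qquad
\omega_l(x):=c\,2^{ln}(1+|2^lx|^2)^{-n},\qquad\int\omega_l=1.
\]

\begin{lemma}\label{lem:decay}
If $n<q\le p<2q$, there is $\eta>0$ such that, for $m\ge1$,
\[
\|(M_0\Delta_mf_j)_j\|_{L^p(\ell^q)}\lesssim2^{-\eta m}\|(f_j)_j\|_{L^p(\ell^q)}.
\]
\end{lemma}

\begin{proof}
The function $\omega_m*|f|$ dominates $\Delta_mf$ and is essentially constant at
scale $2^{-m}$. Hence
\begin{equation}\label{dom}
M_0\Delta_mf\lesssim\cN_\de(\omega_m*|f|)\qquad(\de\le2^{-m}).
\end{equation}
So the estimate holds with a loss $2^{\ka m}$ at $(p,q)=(2n,n)$, $(n,n)$ and
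$(\infty,\infty)$. By linearization and interpolation, it is enough to obtain
decay at $p=q=n+1$.

Let $\de=2^{-m}$, $h=\de^{2/3}$, $F=\Delta_mf$ and
$F_s(y)=\int_0^1F(y-hu\gamma'(s))\,du$. For $s\le1-h$, $0\le u\le1$ and
$1\le t\le2$, we have $t\gamma(s+hu/t)=t\gamma(s)+hu\gamma'(s)+O(h^2)$. Also
$\de|\nabla F|\lesssim\omega_m*|F|$. Shifting $s$ by $hu/t$ and averaging in $u$
gives
\[
M_0F\lesssim\cN_\de\big((\omega_m*g_s)_s\big),\qquad
g_s:=|F_s|+(\de^{1/3}+\mathbf1_{|s|>1-h})|F|.
\]
By nondegeneracy and the van der Corput sublevel estimate, the set of $s$ with
$|\xi\cdot\gamma'(s)|\le\de^{1/6}|\xi|$ has measure $O(\de^{1/(6n)})$. For the
other $s$, the multiplier of $f\mapsto F_s$ is $O(\de^{1/6})$ at $\xi$. Thus
$\int\|F_s\|_r^r\,ds\lesssim\de^{1/(6n)}\|f\|_r^r$ for $r=2$, and also for
$r=n+1$ by interpolation with $L^\infty$. Now apply \eqref{B}.
\end{proof}

\begin{proof}[Proof of the bound in Theorem~\ref{thm:main}]
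Since $\sup_jMf_j\le M(\sup_jf_j)$, the case $q>p$ follows from $q=p$ by
interpolation. Let $r=p/q\in[1,2)$. We have
$Mf\lesssim M_{\rm HL}f+\sum_{m\ge1}\sup_kM_k\Delta_{k+m}f$, and the first term is
covered by~\cite{FeSt}. Fix $m$ and put
\[
G_k:=\sum_j(M_k\Delta_{k+m}f_j)^q,\qquad H_k:=\sum_j|\widetilde\Delta_{k+m}f_j|^q.
\]
As $q\ge2$, the vector-valued Littlewood--Paley inequality bounds
$\|\sum_kH_k\|_r$ by $C\|(f_j)\|_{L^p(\ell^q)}^q$. It therefore suffices to show
that $\|\sum_kG_k\|_r\lesssim m2^{-\eta m}\|\sum_kH_k\|_r$ for some $\eta>0$.

Let $w\ge0$ and $\|w\|_{r'}=1$. Frequency localization and Jensen's inequality
give $G_k\lesssim\omega_{k+m}*G_k$, so
\begin{equation}\label{twosums}
\sum_k\int G_kw\lesssim\sum_k\int G_k\,|(\omega_{k+m}-\omega_k)*w|
+\sum_k\int G_k\,(\omega_k*w).
\end{equation}
The map $w\mapsto((\omega_l-\omega_{l-1})*w)_l$ is bounded from $L^{r'}$ to
$\ell^{r'}(L^{r'})$, by interpolation between $2$ and $\infty$. By H\"older's
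inequality and Lemma~\ref{lem:decay}, the first sum is
$\lesssim m2^{-\eta m}(\sum_k\|H_k\|_r^r)^{1/r}$, which is acceptable.

Next let $u$ be a weight with $u(x)\lesssim(1+|x-y|)^{2n}u(y)$. On a unit cube
$Q$, apply the scalar case of Lemma~\ref{lem:decay} to $f\mathbf1_{CQ}$. The rest
of $f$ contributes $O(2^{-m}\int|f(y)|(1+|x-y|)^{-4n}dy)$ at $x\in Q$. Hence
$\int(M_0\Delta_mf)^qu\lesssim2^{-\eta m}\int|f|^qu$. After rescaling, this
applies to $u=\omega_k*w$. It bounds the second sum in \eqref{twosums} by
$C2^{-\eta m}\int\sum_kH_k\,M_{\rm HL}w$, which is also acceptable.
\end{proof}

\begin{proof}[Proof of the bound in Theorem~\ref{thm:weights}]
For $0<\alpha<p-n$ we argue as in~\cite{DV,GS1}. Choose $r>1$ with $p/r>n$ and
$a:=\alpha r'/p<1$. The weight $w=|x|^{-a}$ satisfies $Mw\lesssim w$, because
$\gamma'\neq0$. H\"older's inequality gives
$(Mf)^p|x|^\alpha\lesssim M(f^rw^{1-r})^{p/r}$, and we apply the unweighted bound
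on $L^{p/r}$.

Let $-1<\alpha<0$. Use \eqref{C} and \eqref{dom} with $\de=\sigma2^{-m}$, and
interpolate with $L^\infty$. This gives
$\int_{B(0,\sigma)}(M_0\Delta_mf)^p\lesssim(2^m/\sigma)^\ka\sigma\|f\|_p^p$, and
the frequencies $|\xi|\lesssim1$ obey the same bound with $m=0$. Taking a
geometric mean with Lemma~\ref{lem:decay} and summing in $m$, we get
\[
\int_{B(0,\sigma)}(M_0f)^p\lesssim\sigma^{1-\ka}\int_{B(0,C)}f^p
\qquad(\sigma\lesssim1,\ \ka>0).
\]
On the annulus $|x|\sim2^{-l}$, the dilations $t\ll2^{-l}$ involve only the values
of $f$ on a comparable annulus, and the unweighted bound applies. If
$\ka<1+\alpha$, the other dilations contribute at most a constant times
\[
\sum_l2^{-l\alpha}\sum_{k\le l+C}2^{(k-l)(1-\ka)}\int_{|y|\lesssim2^{-k}}f^p
\lesssim\sum_k2^{-k\alpha}\int_{|y|\lesssim2^{-k}}f^p\lesssim\int f^p|y|^\alpha.
\qedhere
\]
\end{proof}

\section{Preliminaries}\label{s:pre}

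\subsection{Boxes and cells}
Let $V:[-1,1]\to\R^{d+1}$ be $C^d$, with $V,V',\dots,V^{(d)}$ everywhere
independent. For $b=(b_0,\dots,b_d)$, put
\[
U_b(s):=\Big\{\sum_iy_iV^{(i)}(s):|y_i|\le\de^{b_i}\Big\}.
\]
Call $(b,v)$ \emph{admissible} if $0\le b_{i+1}-b_i\le v$ for all $i$. In that
case Taylor's formula gives
\begin{equation}\label{frame}
U_b(s')\subset CU_b(s)\qquad\text{if }|s-s'|\lesssim\de^v.
\end{equation}
Indeed, the remainder of order $d-i$ in the expansion of $\de^{b_i}V^{(i)}(s')$ is
$O(\de^{b_d})$. Partition $[-1,1]$ into dyadic intervals $\tau$ with
$\de^v/2<|\tau|\le\de^v$ and centers $s_\tau$. For each $\tau$, tile $\R^{d+1}$ by
translates $T$ of $U_b(s_\tau)$. The sets $T\times\tau$ are the
\emph{$(b,v)$-cells}.

Unless stated otherwise, $V$ is $\Gamma:=(\gamma,1)$ and $d=n$. Put
$\pi_s(x,t):=x-t\gamma(s)$ and $B_b(s):=\pi_sU_b(s)$. Then $B_b(s)$ is the box
associated with $V=\gamma'$ and $(b_1,\dots,b_n)$. In the situation of
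\eqref{frame},
\begin{equation}\label{frame2}
B_b(s')\subset CB_b(s),\qquad\de^{b_0}(\gamma(s')-\gamma(s))\in CB_b(s).
\end{equation}

\subsection{Two \texorpdfstring{$L^2$}{L2} estimates}

\begin{lemma}\label{lem:peaks}
For any $V$ as above there are constants $C_0,C_1$ with the following property.
Let $(b,v)$ and $(b',v)$ be admissible, with $b'\le b$ and $b_0'=b_0$. Suppose
that $b_i'-b_{i-1}\ge v-\ka$ whenever $b_i'\ne b_i$. Given $f\ge0$, $K\ge1$ and
$\alpha>0$, call $(z,s)$ a peak if
\[
\fint_{z+KU_b(s)}f\ge\max\Big\{\alpha,\ C_1\fint_{z+C_0KU_{b'}(s)}f\Big\}.
\]
Then, for $2\le p<\infty$ and uniformly in $K$,
\[
\de^{|b|}\,\#\{(b,v)\text{-cells containing a peak}\}
\lesssim\de^{-\ka}\alpha^{-p}\|f\|_p^p.
\]
\end{lemma}

\begin{proof}
Fix an even probability density $\varphi\in C_c^\infty(-2,2)$ which is positive on
$[-1,1]$. Let $\phi_{b,s}$ be the density of $CK\sum_i\de^{b_i}y_iV^{(i)}(s)$,
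where the $y_i$ are independent with density $\varphi$. Put
$\psi_s=\phi_{b,s}-\phi_{b',s}$. Choose $C$, $C_0$, $C_1$ large, in this order. By
\eqref{frame}, $f*\psi_s(z)\gtrsim\alpha$ throughout every cell containing a peak.
A cell has measure $\sim\de^{|b|+v}$, so it suffices to prove
$\int\|f*\psi_s\|_p^p\,ds\lesssim\de^{v-\ka}\|f\|_p^p$. By Plancherel's theorem
and interpolation with $L^\infty$, this follows from
$\int|\widehat\psi_s(\zeta)|\,ds\lesssim\de^{v-\ka}$.

Put $a_i(s)=CK\de^{b_i}\zeta\cdot V^{(i)}(s)$, so that
$\widehat\phi_{b,s}(\zeta)=\prod_i\widehat\varphi(a_i(s))$. Changing one factor at
a time gives
\[
|\widehat\psi_s(\zeta)|\lesssim\sum_{i:\,b_i'\ne b_i}\de^{b_i'-b_{i-1}}
\frac{|\dot a_{i-1}(s)|}{\prod_{j<i}(1+a_j(s)^2)}.
\]
Split $[-1,1]$ into $O(1)$ intervals, on each of which
$|\zeta\cdot V^{(l)}|\gtrsim|\zeta|$ for some $l$. If $l\ge i$, then
$\dot a_{i-1}$ has at most $d$ zeros there by Rolle's theorem, and the fraction
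has integral $O(1)$. If $l<i$, then $|\dot a_{i-1}|\lesssim|a_l|$ because
$b_l\le b_{i-1}$, and the fraction is bounded.
\end{proof}

\begin{lemma}\label{lem:plane}
Let $\mu,\nu$ be measures of mass at most one on a fixed bounded subset of $\R^2$,
and put $\mu^*(r)=\sup_z\mu(B(z,r))$. For $0<h<1$,
\[
(\mu\times\nu)\{((x,y),(a,c)):|y-ax-c|\le Ch\}
\lesssim h\sum_{h\le r\le1\text{ dyadic}}\big(r^{-3}\mu^*(r)\nu^*(r)\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Take a Schwartz function $\chi\ge0$ with compactly supported Fourier transform and
$\chi\ge1$ on a large interval. The left side is at most
\[
\iint\chi(a)\chi\Big(\frac{y-ax-c}h\Big)d\mu\,d\nu
\lesssim h\int_{|\xi|\lesssim1/h}\Big|\int u_\xi(a)e^{-ic\xi}d\nu(a,c)\Big|\,d\xi,
\]
where $u_\xi(a)=\chi(a)\widehat\mu(a\xi,-\xi)$. The range $|\xi|\le1$ is covered
by the term $r=1$. For $|\xi|\sim1/r$, the spectrum of $u_\xi$ lies in
$[-C/r,C/r]$. By Plancherel and Cauchy--Schwarz, this range contributes at most a
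constant times
\[
h\Big(r\int\frac{|\widehat\mu(\zeta)|^2\,d\zeta}{(1+r|\zeta|)^{10}}\Big)^{1/2}
\Big(\int_{|\zeta|\lesssim1/r}|\widehat\nu|^2\Big)^{1/2}.
\]
Finally, $\int_{|\zeta|\le R}|\widehat\mu|^2\lesssim R^2\mu^*(1/R)$, and likewise
for $\nu$.
\end{proof}

\subsection{Branching functions}
A \emph{configuration} is a sequence $\de\to0$ together with a random triple
$(J,Z,S)$ for each $\de$. Here $J$ takes finitely many values, $Z$ lies in a fixed
bounded subset of $\R^{n+1}$, and $S\in[-1,1]$. Let $\cD$ be the set of admissible
$\bx=(b,v)$ with $b_0\ge0$, and write $\be_0,\dots,\be_n,\be_*$ for the coordinate
vectors of $b_0,\dots,b_n,v$. Let $X_\bx$ be the $\bx$-cell containing $(Z,S)$.

For a discrete random variable $X$, let $\PP(X)$ be the probability of the value
that $X$ takes. Put $\iota(X)=\log_\de\PP(X)$ and
$\iota(X|Y)=\iota(X,Y)-\iota(Y)\ge0$. If $X$ takes at most $\de^{-a}$ values for
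each value of $Y$, then
\begin{equation}\label{tail}
\PP\{\iota(X|Y)>a+\ka\}\le\de^\ka.
\end{equation}
Call $X$ and $Y$ \emph{equivalent} if each takes $\lessapprox1$ values given the
other. Then $\iota(X)-\iota(Y)\to0$ in probability. By \eqref{frame},
\begin{equation}\label{compare}
X_{\bx'}\text{ takes }O(\de^{-|(\bx'-\bx)_+|})\text{ values for each value of }X_\bx.
\end{equation}

The configuration is \emph{regular} if there are functions $P,N:\cD\to\R$, its
\emph{branching functions}, such that for every $\bx\in\cD$
\[
\iota(X_\bx|J)\to|b|+P(\bx),\qquad\iota(X_\bx)\to|b|+N(\bx)
\qquad\text{in probability}.
\]
Thus $\de^{-N(\bx)}$ is essentially the total volume of the occupied tiles. In
each argument below, \emph{typical} samples are those in an event of probability
$1-o(1)$ on which the finitely many quantities under discussion are within $o(1)$
of their limits. If $\iota(X)\to a$, then the typical samples in any event of
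probability $\gtrsim1$ realize $\approx\de^{-a}$ values of $X$.

\begin{lemma}\label{lem:reg}
Every configuration becomes regular after passing to a subsequence and
conditioning on events of probability $\gtrapprox1$.
\end{lemma}

\begin{proof}
Let $\PP'$ be obtained by such a conditioning. Then $\PP'\lessapprox\PP$, and
$\PP'\{\PP'(Y)\le\de^\ka\PP(Y)\}\le\de^\ka$ for every discrete $Y$. So
conditioning changes $\iota(Y)$ by $o(1)$ in probability. Enumerate a dense subset
of $\cD$. By \eqref{tail} and pigeonholing, there is an event of probability at
least $c_l>0$ on which $\iota(X_\bx|J)$ and $\iota(X_\bx)$ are constant up to
$1/l$ for the first $l$ points $\bx$. Let $l\to\infty$ slowly and take a diagonal
subsequence. By \eqref{tail} and \eqref{compare}, the convergence extends to all
of $\cD$.
\end{proof}

\begin{lemma}\label{lem:sub}
The functions $P,N$ are Lipschitz, nonincreasing in $b$ and nondecreasing in $v$,
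and $\partial_vP\le1$. Suppose that $\bx\le\bx'$ and $\mathbf h\ge0$, and that
$\mathbf h$ and $\bx'-\bx$ have disjoint supports. If the four points lie in
$\cD$, then
\begin{equation}\label{sub}
P(\bx'+\mathbf h)-P(\bx')\le P(\bx+\mathbf h)-P(\bx)\le N(\bx+\mathbf h)-N(\bx).
\end{equation}
\end{lemma}

\begin{proof}
The first assertions follow from \eqref{tail} and \eqref{compare}. The expectation
of $\iota$ is the Shannon entropy divided by $\log(1/\de)$, and by \eqref{tail} it
has the same limit as $\iota$. By \eqref{frame}, $X_{\bx'+\mathbf h}$ is
equivalent to $(X_{\bx'},X_{\bx+\mathbf h})$. So \eqref{sub} says that
conditioning reduces entropy.
\end{proof}

\section{A model case}\label{s:model}

This section is only an illustration and is not used later. Suppose that the $f_j$
in \eqref{A} are indicators of unions of boxes
$\de^{1/n}\times\de^{2/n}\times\dots\times\de$, and that each relevant curve meets
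$\de^{-\theta/n}$ of these boxes. The boxes with $b_i=1-(n-i)v$, $0\le v\le1/n$,
lead from $\de$-balls to the planks $1\times\de^{1/n}\times\dots\times\de$.

Pretend that $P=\theta v-\sum_i\dd_ib_i$ up to a constant. If the boxes cannot be
thickened for free, then $\dd_n>0$, and Lemma~\ref{lem:inc} gives
$\dd_i\ge\theta$ for $i=n-1,\dots,0$ in turn. Along the path, the logarithm of the
total volume of the occupied boxes grows at the rate
$\pp'=\theta+\sum_i(n-i)\dd_i$. If the logarithm of the volume of their union
grows at the rate $\qq'$, then \eqref{A} amounts to $\pp'-\qq'/2\ge n\theta$.
C\'ordoba's argument gives $\qq'\le2\sum_i(n-i)\dd_i$, which leaves only $\theta$.
Lemma~\ref{lem:step} recovers the missing $(n-1)\theta$, and Section~\ref{s:path}
removes the assumption of linearity.

\section{Inequalities for the branching functions}\label{s:ineq}

Fix a regular configuration.

\subsection{Incidences}

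\begin{lemma}\label{lem:inc}
Let $\bx=(b,v)\in\cD$ with $b_{i+1}-b_i=v>0$. Put $\mathbf a=\be_i+\be_{i+1}$ and
$\mathbf a'=\be_{i+1}+\be_*$, and let $L>0$ satisfy $\bx+L\mathbf a\in\cD$. With
$\Xi(r)=P(\bx+r\mathbf a)+P(\bx+r\mathbf a')-2P(\bx)$, we have
\begin{equation}\label{inc}
P(\bx+L\mathbf a+L\be_*)-P(\bx)\le\Xi(L)-\tfrac12\min_{0\le r\le L}\Xi(r).
\end{equation}
\end{lemma}

\begin{proof}
Consider an $\bx$-cell $T\times\tau$, and let $z^0$ be the center of $T$. Let
$x_0,\dots,x_n$ be the linear coordinates for the basis
$\de^{b_l}\Gamma^{(l)}(s_\tau)$. For $s\in\tau$, put
\[
a(s):=\frac{x_{i+1}(\Gamma^{(i)}(s))}{x_i(\Gamma^{(i)}(s))},\qquad
\lambda_s:=x_{i+1}-a(s)x_i.
\]
Since $\Gamma^{(i)}\in C^1$, we have $a(s_\tau)=0$ and $a'=(1+o(1))\de^{-v}$ on
$\tau$. To a sample in this cell, attach the \emph{point} $(x_i,x_{i+1})(Z-z^0)$
and the \emph{line} with slope and intercept $(a(S),\lambda_S(Z-z^0))$. The point
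lies on the line.

Let $0\le r\le L$. Together with $X_\bx$, the dyadic square of side $\sim\de^r$
containing the point is equivalent to $X_{\bx+r\mathbf a}$. The corresponding
square for the line is equivalent to $X_{\bx+r\mathbf a'}$. To see the latter,
evaluate $\lambda_s$ on $\de^{b_l}\Gamma^{(l)}(s)$. The value is $0$ for $l=i$ and
$1+o(1)$ for $l=i+1$. For the other $l$ it is $O(\de^L)$, by \eqref{frame} for
$\bx+L\mathbf a$. So two samples in the cell have lines within $O(\de^r)$ exactly
when $|s-s'|\lesssim\de^{v+r}$ and $z-z'\in CU_{b+r\be_{i+1}}(s)$.

Conditionally on $(J,X_\bx)$, these two squares therefore typically have masses
$\approx\de^{h_1(r)}$ and $\approx\de^{h_2(r)}$, where
\[
h_1(r)=2r+P(\bx+r\mathbf a)-P(\bx),\qquad h_2(r)=r+P(\bx+r\mathbf a')-P(\bx).
\]
For $r=L$ the pair of squares typically has mass $\approx\de^{2L+D}$, where $D$ is
the left side of \eqref{inc}. Let $r$ range over a $\ka$-net of $[0,L]$ containing
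$0$ and $L$. Fix a value of $(J,X_\bx)$ for which at least half of the conditional
mass is typical. Let $\mu$ and $\nu$ be the conditional laws of the point and the
line, restricted to the $\de^L$-squares realized by typical samples. There are
$\gtrapprox\de^{-2L-D}$ incident pairs of such squares. Since
$h_1(r)+h_2(r)=3r+\Xi(r)$, Lemma~\ref{lem:plane} gives
\[
\de^{3L+\Xi(L)}\de^{-2L-D}\lessapprox\de^{L-C\ka}\max_r\de^{\Xi(r)/2}.
\]
Let $\de\to0$ and then $\ka\to0$.
\end{proof}

\subsection{Envelopes}

\begin{lemma}\label{lem:cor}
Let $(c,u)\in\cD$ and $0<L\le c_0$, and put $E=N(c-L\be_0,u+L)-N(c,u+L)$. There is
$u'\in[u,u+L]$ such that
\[
N(c\wedge\ell_{c_0-L,u'},u')\le N(c,u)+2E.
\]
\end{lemma}

\begin{proof}
For each interval $\tau$ at scale $\de^u$, let $Y_\tau$ be the union of the tiles
of the $(c,u)$-cells over $\tau$ that contain typical samples. Then
$\sum_\tau|Y_\tau|\lessapprox\de^{-N(c,u)}$. Let $\ka=L/m$ with $m$ a large
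integer. For $0\le l\le m$, put $u_l=u+L-l\ka$ and $c^l=c\wedge\ell_{c_0-L,u_l}$,
so that $c^0=c-L\be_0$. Let $d_l$ be the density of $Y_\tau$ in
$Z+CC_0^lU_{c^l}(S)$, where $S\in\tau$.

With probability $1-o(1)$, half of the mass of the cell $X_{(c^0,u+L)}$ is typical.
Such a cell meets $\gtrapprox\de^{E-L}$ typical $(c,u+L)$-cells, so
$d_0\gtrapprox\de^E$. Either $d_{l+1}\ge d_l/C_1$ for all $l<m$, or there is a
first $l$ for which this fails. Along a subsequence, one of these $m+1$
alternatives has probability $\gtrsim1$.

In the first case $d_m\gtrapprox\de^E$. Bounded overlap of the dilated tiles then
gives $N(c^m,u)\le N(c,u)+E$, and $E\ge0$. In the second case we apply
Lemma~\ref{lem:peaks} to each $\mathbf1_{Y_\tau}$, with $(b,v)=(c^l,u_l)$,
$b'=c^{l+1}$, $p=2$ and $\alpha\approx\de^E$. If $b_i'\ne b_i$, then
$b_i'-b_{i-1}\ge iu_{l+1}-(i-1)u_l\ge u_l-n\ka$. Summing over $\tau$, we get
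$N(c^l,u_l)\le N(c,u)+2E+n\ka$. Let $m\to\infty$ and use the continuity of $N$.
\end{proof}

For $(b,v)\in\cD$ such that $i\mapsto b_i$ is concave, define the Lipschitz
function
\[
Q(b,v):=\min_{0\le u\le v}N(b\wedge\ell_{b_0,u},u).
\]
It measures the most economical cover of the occupied boxes by envelopes. Put
\[
\bg_\Lambda:=\be_*-\sum_i(\Lambda-i)_+\be_i.
\]

\begin{lemma}\label{lem:step}
Let $1\le k\le n$ and $\bx=(b,v)\in\cD$, with $b$ concave and $b_i=b_0+iv$ for
$i\le k$. Let $0<k\eta\le b_0$, and put
$E(\Lambda)=P(\bx+k\eta\be_*-\Lambda\eta\be_0)-P(\bx+k\eta\be_*)$. Then
\begin{equation}\label{step}
Q(\bx+\eta\bg_k)-Q(\bx)\le\max_{0\le\Lambda\le k}
\big\{2E(\Lambda)+P(\bx+\eta\bg_k)-P(\bx+\eta\bg_\Lambda)\big\}.
\end{equation}
\end{lemma}

\begin{proof}
Note that $\bx+\eta\bg_\Lambda=(b\wedge\ell_{b_0-\Lambda\eta,v+\eta},v+\eta)$. Let
$\Lambda$ be the largest number in $[0,k]$ for which some $u\in[0,v+\eta]$
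satisfies
\begin{equation}\label{stop}
N(b\wedge\ell_{b_0-\Lambda\eta,u},u)\le Q(\bx)+2E(\Lambda).
\end{equation}
It exists, since the set of such numbers is closed and contains $0$.

Suppose that $\Lambda<k$ and $u<v+\eta$. Apply Lemma~\ref{lem:cor} to
$c=b\wedge\ell_{b_0-\Lambda\eta,u}$ with $L$ small. By \eqref{sub}, the number $E$
there is at most $E(\Lambda+L/\eta)-E(\Lambda)$. As $N$ is nonincreasing in $b$,
we obtain \eqref{stop} for $\Lambda+L/\eta$ and $u'$. This contradicts maximality.

If $\Lambda=k$, the left side of \eqref{stop} is at least $Q(\bx+\eta\bg_k)$. If
$u=v+\eta$, it equals $N(\bx+\eta\bg_\Lambda)$, and \eqref{sub} gives
\[
Q(\bx+\eta\bg_k)\le N(\bx+\eta\bg_k)
\le N(\bx+\eta\bg_\Lambda)+P(\bx+\eta\bg_k)-P(\bx+\eta\bg_\Lambda).\qedhere
\]
\end{proof}

\section{The estimate along a path}\label{s:path}

Let $\cB$ be the set of concave sequences $0=\beta_0\le\beta_1\le\dots\le\beta_n\le1$.
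Fix $\beta\in\cB$, and put $v_k=\beta_k-\beta_{k-1}$ and $v_{n+1}=0$. For
$v_{k+1}\le v\le v_k$, set $k(v)=k$ and
\[
b_i(v):=\begin{cases}\beta_k-(k-i)v,&i\le k,\\ \beta_i,&i\ge k.\end{cases}
\]
Then $\bx(v):=(b(v),v)$, $0\le v\le v_1$, is a polygonal path in $\cD$. Each
$b(v)$ is concave and $b(v)\ge\beta$. The path starts at
$b(0)=(\beta_n,\dots,\beta_n)$ and ends at $b(v_1)=\beta$. Moreover
$b_0'(v)=-k(v)$, so $\int_0^{v_1}k=\beta_n$. Given a regular configuration, define
\[
\pp(v):=P(\bx(v)),\qquad\qq(v):=Q(\bx(v)),\qquad
\theta(v):=\partial_vP(b(0),v)\in[0,1].
\]

\begin{proposition}\label{prop:path}
Suppose that there is $\ep>0$ such that, for each $k$, each $v\in(v_{k+1},v_k)$
and all sufficiently small $h>0$,
\begin{equation}\label{NS}
P(\bx(v)-h\be_k)-P(\bx(v))\ge\ep h.
\end{equation}
Then, for almost every $v\in[0,v_1]$,
\begin{equation}\label{path}
\pp'\ge(k+1)\theta,\qquad\pp'-\tfrac12\qq'\ge k\theta.
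\end{equation}
Moreover, $\pp'\ge k+k\theta$ for almost every $v$ such that $P+b_0$ is
independent of $b_0$ near $\bx(v)$.
\end{proposition}

\subsection{Linear tangents}
Fix $k$, and work in the variables $(b_0,\dots,b_k,v)$. Put $\bg=\bg_k$,
$\mathbf1=\be_0+\dots+\be_k$, and
\[
\cC:=\{(b,v)\in\R^{k+2}:b_{i+1}-b_i\le v\text{ for }i<k\},\qquad
\Pi:=\operatorname{span}(\mathbf1,\bg).
\]
The plane $\Pi$ is the edge of $\cC$ on which all the inequalities are equalities.
A \emph{tangent} of $\Phi$ at $\bx$ is a locally uniform limit of
$\eta^{-1}(\Phi(\bx+\eta\,\cdot)-\Phi(\bx))$ along a sequence $\eta\to0$.

\begin{lemma}\label{lem:lin}
Let $\Phi$ be Lipschitz on $\cC\cap\{b_k<0\}$, and suppose that its mixed second
derivatives are nonpositive distributions in the interior. Then at almost every
point of $\Pi\cap\{b_k<0\}$, every tangent of $\Phi$ is linear.
\end{lemma}

\begin{proof}
Modulo the directional derivatives $D_{\mathbf1}$ and $D_\bg$, we have
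$\sum\partial_i\equiv0$ and $\sum i\partial_i\equiv-\partial_v$. Hence
\[
\sum_{i<j}(j-i)^2\partial_i\partial_j
=\sum_i\partial_i\sum_jj^2\partial_j-\Big(\sum_ii\partial_i\Big)^2\equiv-\partial_v^2,
\qquad\sum_i(k+1-i)\partial_i\partial_v\equiv\partial_v^2.
\]
Consider the positive measure
\[
\mu:=-\sum_{i<j}(j-i)^2\partial_i\partial_j\Phi-\sum_i(k+1-i)\partial_i\partial_v\Phi
\]
on the interior. It dominates the absolute value of every mixed derivative, and it
equals $D_{\mathbf1}u_1+D_\bg u_2$ with $u_1,u_2$ bounded. Test it against
products of a function of $(b_k,v)$ and a function of the $k$ variables
$v-b_{i+1}+b_i$. The latter are constant along $\Pi$, so the $\eta$-neighborhood
of a compact set $\mathcal K\subset\Pi\cap\{b_k<0\}$ has $\mu$-measure
$O(\eta^k)$. Thus $\int_{\mathcal K}\mu(B(\bx,\eta))\,d\bx=O(\eta^{k+2})$.
Dividing by $\eta^{k+1}$ and summing over dyadic $\eta$ shows that
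$\mu(B(\bx,\eta))=o(\eta^{k+1})$ for almost every $\bx\in\mathcal K$.

At such a point all mixed derivatives of a tangent vanish. As $\cC$ is convex, the
tangent has the form $\sum_if_i(b_i)+f(v)$ with Lipschitz functions on $\R$. By
Rademacher's theorem for $\Phi|_\Pi$, we may also assume that
$\sum_if_i(r+iv)+f(v)$ is linear in $(r,v)\in\R^2$. Any $k+1$ of these $k+2$ terms
can be removed by $k+1$ directional derivatives in $(r,v)$. So the remaining
function has vanishing derivative of order $k+1$. A Lipschitz polynomial is
affine, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:path}}
Freeze $b_i=\beta_i$ for $i>k$, and consider $v\in(v_{k+1},v_k)$. Interior points
of $\cD$ are understood relative to this slice. For almost every $v$, define
\[
\bar\theta(v):=\inf\{\partial_vP(b,v):b\in\mathbb Q^{k+1},\ (b,v)\in\operatorname{int}\cD,\
b_i<b_i(v)\text{ for }i\le k\}.
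\]
By \eqref{sub}, $\bar\theta\ge\theta$. Fix a Lebesgue point $v_0$ of $\bar\theta$
at which all these derivatives, as well as $\theta$, $\pp'$ and $\qq'$, exist.
Write $\vartheta=\bar\theta(v_0)$.

\medskip\noindent\textbf{Step 1. The first tangent.}
Along a common sequence, take tangents $P_1,Q_1$ of $P,Q$ at $\bx(v_0)$. They are
defined on $\cC\cap\{b_k\le0\}$ and $\Pi\cap\{b_k\le0\}$, respectively. They
inherit monotonicity, the first inequality in \eqref{sub}, \eqref{inc} for $i<k$,
and \eqref{step}, since these statements are homogeneous. Also
\begin{equation}\label{axis}
P_1(v\bg)=v\pp'(v_0),\qquad Q_1(v\bg)=v\qq'(v_0),\qquad P_1(-\be_k)\ge\ep.
\end{equation}

We claim that $\partial_vP_1=\vartheta$ in the interior of the convex set
\[
\cR:=\Big\{v\bg-\sum_iy_i\be_i:v\in\R,\ 0\le y_0\le\dots\le y_k\Big\}.
\]
If $b^*$ competes in the definition of $\bar\theta(v_0)$, then $b\ge b^*$ near
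$\bx(v_0)$. So \eqref{sub} gives $\partial_vP_1\le\partial_vP(b^*,v_0)$.
Conversely, take a segment $\{b\}\times[v',v'']$ near $\bx(v_0)$ in the interior
of $\bx(v_0)+\cR$. The increment of $P$ on it is at least
$\int_{v'}^{v''}\bar\theta$, first for rational $b$ and then by continuity for all
$b$. Since $v_0$ is a Lebesgue point, the claim follows.

\medskip\noindent\textbf{Step 2. The second tangent.}
By \eqref{axis}, the set $\mathcal A$ of $a\in(-1,0)$ with
$\frac d{da}P_1(a\be_k)<0$ has positive measure. Let $\mathbf y=a\mathbf1+v\bg$
with $a\in\mathcal A$ and $v<-1$. For almost every such $\mathbf y$, the
derivatives $D_\bg P_1$ and $D_\bg Q_1$ exist, and by Lemma~\ref{lem:lin} the
function $P_1$ has a linear tangent. The points of $\cC$ near $\mathbf y$ lie in
$\cR$, so this tangent has the form
\[
P_2(b,v)=\vartheta v-\sum_{i=0}^k\dd_ib_i,\qquad\dd_i\ge0.
\]
Both $\mathbf y$ and $a\be_k$ lie in $\cR$. Their difference $\mathbf w$ has
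$k$th coordinate zero, and positive $i$th coordinate for $i<k$. By \eqref{sub} and
Step~1, $D_{\mathbf w}\partial_kP_1\le0$ in the interior of $\cR$. Comparing
increments in the direction $-\be_k$ at the two points gives
$\dd_k\ge-\frac d{da}P_1(a\be_k)>0$.

For $i<k$, apply \eqref{inc} to $P_2$ at the point $\sum_{j<i}\be_j$ with $L=1$.
Here $\Xi(r)=r(\vartheta-\dd_i-2\dd_{i+1})$, so
\[
\dd_{i+1}\le\tfrac12(\dd_i+2\dd_{i+1}-\vartheta)_+.
\]
Thus $\dd_{i+1}>0$ implies $\dd_i\ge\vartheta$. By descending induction,
$\dd_i\ge\vartheta$ for all $i<k$, which is trivial if $\vartheta=0$. In
particular,
\[
D_\bg P_1(\mathbf y)=\vartheta+\sum_i(k-i)\dd_i\ge k\dd_0+k\vartheta\ge(k+1)\vartheta.
\]
If $P+b_0$ is independent of $b_0$ near $\bx(v_0)$, then $\dd_0=1$ and
$D_\bg P_1(\mathbf y)\ge k+k\vartheta$. Finally, \eqref{step} gives
$\Lambda\in[0,k]$ such that
$D_\bg Q_1(\mathbf y)\le2\Lambda\dd_0+\sum_i[(k-i)-(\Lambda-i)_+]\dd_i$. Therefore
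\begin{align*}
D_\bg(2P_1-Q_1)(\mathbf y)
&\ge2\vartheta+(k-\Lambda)\dd_0+\sum_{1\le i<k}[(k-i)+(\Lambda-i)_+]\dd_i\\
&\ge[2+(k-\Lambda)+(k-1)+(\Lambda-1)_+]\vartheta\ge2k\vartheta.
\end{align*}

\medskip\noindent\textbf{Step 3. Returning to the path.}
By Fubini's theorem, there is $a\in\mathcal A$ for which these inequalities hold
for almost every $v<-1$. Integrate them over $[-L,-1]$. On the line
$a\mathbf1+\R\bg$, the functions $P_1,Q_1$ differ by $O(1)$ from their values in
\eqref{axis}. Divide by $L$, let $L\to\infty$, and use $\vartheta\ge\theta(v_0)$.
This proves the proposition.\qed

\section{Proof of Theorem~\ref{thm:single}}\label{s:proof}

All three estimates have the form
\begin{equation}\label{common}
\Big\|\sum_j(\cN_\de g_j)^d\Big\|_{L^r(B(0,\sigma))}\lesssim\de^{-\ka}\sigma\|F\|_r,
\qquad F:=\sum_j\int g_{j,s}^d\,ds.
\end{equation}
Here $(d,r)$ is $(n,2)$, $(n+1,1)$ and $(n,1)$, respectively. We have $\sigma=1$
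except in \eqref{C}, and there is only one $j$ except in \eqref{A}, where we may
take finitely many. Suppose that \eqref{common} fails for some $\ka>0$. It is
trivial when $\de$ is bounded below, so it fails along a sequence $\de\to0$.

\subsection{Choosing the configuration}
We may assume that all functions are supported in a fixed ball. Replace each $g_j$
by several equal multiples of itself with the same sum of $d$th powers, and
rescale. We may then assume that $1\le\iint g_{j,s}^d\le2$, so that
$\|F\|_r\gtrsim\#\{j\}$. For $\beta\in\cB$, $K\ge1$ and an interval $I$, define
\[
g_j^{\beta,K}(z,s):=\fint_{\pi_sz+KB_\beta(s)}g_{j,s},\qquad
G_{j,I}^{\beta,K}(z):=\int_Ig_j^{\beta,K}(z,s)\,ds\lesssim\de^{-1}.
\]
We omit $K$ if $K=1$, and $I$ if $I=[-1,1]$. Enlarging $\de$ by a bounded factor,
we may assume that it is dyadic and that \eqref{common} fails with
$\sup_tG_j^{(0,1,\dots,1)}(x,t)$ in place of $\cN_\de g_j(x)$.

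Let $\cB_\de$ consist of the $\lessapprox1$ sequences in $\cB$ for which all
$\de^{\beta_i}$ are powers of two. Put $\ep=\ka/(4nd)$. The \emph{type} of $(j,z)$
is a sequence in $\cB_\de$ maximizing $\de^{\ep|\beta|}G_j^\beta(z)$. If the type
is $\beta$, then $G_j^{(0,1,\dots,1)}(z)\le\de^{-n\ep}G_j^\beta(z)$. For each
$\beta$, each $j$ and each dyadic cube of side $\de^{\beta_n}$ in $\R^n$, consider
the points $z\in B(0,\sigma)\times[1,2]$ of type $\beta$ above that cube. If there
are any, keep one at which $G_j^\beta$ is maximal up to a factor two.

We may discard the kept pairs $(j,z)$ with $G_j^\beta(z)\le1$, and the cubes that
carry at most $\de^d\#\{j\}$ pairs, since their contributions satisfy
\eqref{common}. Dyadic pigeonholing then gives a type $\beta_\de$, a number
$\lambda\ge1$, and a set $\cZ$ of kept pairs of this type with
$G_j^{\beta_\de}(z)\sim\lambda$, such that
\begin{equation}\label{fail}
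\lambda^d\,\#\cZ\,\min(\rho,\sigma)^n\,|\Omega|^{-1/r'}
\gtrapprox\de^{-\ka/2}\sigma\|F\|_r.
\end{equation}
Here $\rho$ is the side of the cubes and $\Omega$ is the union of those used by
$\cZ$. Each of them carries about the same number of pairs. Pass to a subsequence
along which $\beta_\de\to\beta\in\cB$. Then $\rho\approx\de^{\beta_n}$.

Choose $(J,Z)$ uniformly in $\cZ$, and then choose $S$ with density
$g_J^{\beta_\de}(Z,s)/G_J^{\beta_\de}(Z)$. Call this law $\PP_0$. Since
$\int g_j^{\beta_\de}(z,s)^d\,ds\lesssim\de^{-n}$, we have
$\de\le g_J^{\beta_\de}(Z,S)\le\de^{-C}$ with probability $1-o(1)$. By
pigeonholing and Lemma~\ref{lem:reg}, we can condition to a regular configuration
$\PP\lessapprox\PP_0$ in which
\[
g_J^{\beta_\de}(Z,S)\sim\alpha,\qquad|\gamma(S)|+\de\approx\de^w,\qquad\sigma\approx\de^u.
\]
Here $\alpha$ depends only on $\de$, and $w,u\in[0,1]$ are constants. We use the
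notation of Section~\ref{s:path} for the limit $\beta$.

\subsection{Verifying \eqref{NS}}
Suppose that $v_k>v_{k+1}$. For small $h>0$, the sequence $\beta':=\beta-h\be_k$
belongs to $\cB$ and $\beta'_1>0$. If $K\lessapprox1$, then
$KB_{\beta'}(s)\subset B_{\beta''}(s)$ for some $\beta''\in\cB_\de$ tending to
$\beta'$. Indeed, multiply $\beta'$ by a suitable factor $1-o(1)$ and round its
increments down. The definition of type gives
\begin{equation}\label{max}
G_j^{\beta',K}(z)\lessapprox\de^{\ep h}\lambda\qquad((j,z)\in\cZ).
\end{equation}
Let $\tau\ni S$ be the dyadic interval at a given scale $\de^v$. Under $\PP_0$ and
given $(J,Z)$, both $G_{J,\tau}^{\beta',K}/G_{J,\tau}^{\beta_\de}$ and
$g_J^{\beta',K}/g_J^{\beta_\de}$ have expectation at most
$G_J^{\beta',K}/G_J^{\beta_\de}$. By Markov's inequality and
$\PP\lessapprox\PP_0$, we may require typical samples to satisfy
\begin{equation}\label{markov}
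G_{J,\tau}^{\beta',K}(Z)\lessapprox\de^{\ep h}G_{J,\tau}^{\beta_\de}(Z),\qquad
g_J^{\beta',K}(Z,S)\lessapprox\de^{\ep h}\alpha.
\end{equation}

Let $v\in(v_{k+1},v_k)$, $b=b(v)$ and $b'=b-h\be_k$. Then $b\ge\beta$ and
$b'\wedge\beta=\beta'$. Let $T\times\tau$ and $T'\times\tau$ be the $(b,v)$-cell
and the $(b',v)$-cell of a typical sample. For $s\in\tau$ we have
$\pi_s(T-Z)\subset CB_\beta(s)$. Also, the convolution of the normalized
indicators of $B_\beta(s)$ and $B_{b'}(s)$ is bounded by a constant times that of
$2B_{\beta'}(s)$. For suitable $K_1,K_2\lessapprox1$, these facts and
\eqref{markov} give
\[
\fint_{3T'}G_{J,\tau}^{\beta,K_1}\lessapprox G_{J,\tau}^{\beta',K_2}(Z)
\lessapprox\de^{\ep h}G_{J,\tau}^{\beta_\de}(Z)
\lessapprox\de^{\ep h}\inf_TG_{J,\tau}^{\beta,K_1}.
\]
By Chebyshev's inequality, typical samples with a given $(J,T',\tau)$ realize
$\lessapprox\de^{\ep h-h}$ tiles $T$. Hence $h+P(b,v)-P(b',v)\le h-\ep h$. This is
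\eqref{NS}, so Proposition~\ref{prop:path} applies.

\subsection{Counting the final cells}
Write $[\pp]=\pp(v_1)-\pp(0)$, $[\qq]=\qq(v_1)-\qq(0)$ and $\Theta=\int\theta$.
Integrals in $v$ are over $[0,v_1]$. The pair $(J,Z)$ is equivalent to
$(J,X_{\bx(0)})$, and typically has mass $\approx1/\#\cZ$. Let $\mathsf V$ be
$\de^{|\beta|}$ times the number of values of $(J,X_{\bx(v_1)})$ realized by
typical samples. By the definition of $P$,
\begin{equation}\label{V}
\mathsf V\approx\#\cZ\,\rho^{n+1}\de^{-[\pp]}.
\end{equation}
From now on, $\tau\ni S$ is the interval at scale $\de^{v_1}$. Typically
$\PP(J,Z,\tau)\approx\de^\Theta/\#\cZ$. Comparing with $\PP_0$, we obtain
\begin{equation}\label{shade}
\frac\lambda\alpha\,\de^\Theta\lessapprox
|\{s\in\tau:g_J^{\beta_\de}(Z,s)\sim\alpha\}|\le\de^{v_1}.
\end{equation}
Since $n(v_1-\Theta)\ge\int k(1-\theta)=\beta_n-\int k\theta$, the estimates
\eqref{V} and \eqref{shade} give
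\begin{equation}\label{count}
\lambda^n\,\#\cZ\,\rho^n\lessapprox\de^{[\pp]-\int k\theta}\,\alpha^n\mathsf V.
\end{equation}

\begin{proof}[Proof of \eqref{B}]
Choose a typical sample in each cell counted by $\mathsf V$. For each $s$ in the
set in \eqref{shade}, the integral of $g_s^{n+1}$ over $\pi_sZ+B_{\beta_\de}(s)$
is $\gtrapprox\alpha^{n+1}\de^{|\beta|}$. For fixed $s$, these boxes have overlap
$\lessapprox1$, because $\beta_0=0$. By \eqref{count} and \eqref{path},
\[
\|F\|_1\gtrapprox\lambda\de^\Theta\alpha^n\mathsf V
\gtrapprox\lambda^{n+1}\#\cZ\,\rho^n\de^{\int(k+1)\theta-[\pp]}
\ge\lambda^{n+1}\#\cZ\,\rho^n.
\]
This contradicts \eqref{fail}.
\end{proof}

\subsection{Functions independent of \texorpdfstring{$s$}{s}}
Now let $g_{j,s}=f_j$. Let $E$ be the union of the boxes
$\pi_SZ+B_{\beta_\de}(S)$ over the typical samples. We claim that
\begin{equation}\label{orth}
\alpha^n\mathsf V\lessapprox\de^{-\ka/4}\int_EF.
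\end{equation}
If $\beta=0$, each $j$ has $O(1)$ cells, and this is Jensen's inequality. So
assume that $v_1>0$.

We first show that $v_1=v_2$. Otherwise \eqref{max} holds for
$\beta'=\beta-h\be_1$. Let $(j,z)\in\cZ$ and $s\in I$, where $|I|\sim\de^{v_1-h}$.
By \eqref{frame2}, the boxes $\pi_{s'}z+B_{\beta_\de}(s')$ with $s'\in I$ all lie
in $\pi_sz+KB_{\beta'}(s)$ for some $K\lessapprox1$. Since $\gamma'\ne0$, a given
point lies in these boxes only for a set of $s'$ of measure
$\lessapprox\de^{v_1}$. Hence
$G_{j,I}^{\beta_\de}(z)\lessapprox|I|\,g_j^{\beta',K}(z,s)$. Averaging over
$s\in I$ and summing over $I$ gives $\lambda\lessapprox G_j^{\beta',K}(z)$,
contrary to \eqref{max}.

So the largest $k$ with $v_k=v_1$ is at least $2$. Put $\beta'=\beta-h\be_k$ with
$h<\ka/4$ small. Apply Lemma~\ref{lem:peaks} to each $f_j\mathbf1_E$, with
$V=\gamma'$, $p=n$, $v=v_1$, and the boxes $B_\beta$ and $B_{\beta'}$. Its
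hypothesis holds because $\beta_1'=\beta_1$ and $\beta'_k-\beta_{k-1}=v_1-h$. By
\eqref{markov}, $(\pi_SZ,S)$ is typically a peak of height $\gtrapprox\alpha$ for
a suitable $K\lessapprox1$. By \eqref{frame2}, its cell determines $X_{\bx(v_1)}$
up to $O(1)$ choices. Summing over $j$ proves \eqref{orth}.

\begin{proof}[Proof of \eqref{A}]
The variable $X_{\bx(0)}$ takes $\lessapprox|\Omega|\rho^{-n-1}$ values, so
$\de^{-\qq(0)}\lessapprox|\Omega|$. By definition, $\qq(v_1)=N(c,u')$ for some
$(c,u')\in\cD$ with $c\le\beta$ and $c_0=0$. Typical samples realize
$\lessapprox\de^{-|c|-\qq(v_1)}$ of the $(c,u')$-cells. By \eqref{frame2}, the
boxes coming from one such cell lie in a set of measure $\lessapprox\de^{|c|}$.
Thus $|E|\lessapprox\de^{-[\qq]}|\Omega|$. By \eqref{count}, \eqref{orth},
Cauchy--Schwarz and \eqref{path},
\[
\lambda^n\,\#\cZ\,\rho^n|\Omega|^{-1/2}
\lessapprox\de^{-\ka/4}\de^{[\pp]-\frac12[\qq]-\int k\theta}\|F\|_2
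\le\de^{-\ka/4}\|F\|_2.
\]
This contradicts \eqref{fail}.
\end{proof}

\begin{proof}[Proof of \eqref{C}]
For samples $z=(x,t)$ and $z'=(x',t')$, we have $|x-x'|\le2\sigma$ and
\begin{equation}\label{diff}
x-x'=\pi_s(z-z')+(t-t')\gamma(s).
\end{equation}
Within a $(b,v)$-cell it follows that
$|t-t'|\,|\gamma(s)|\lesssim\sigma+\de^{b_1}$. Now $t-t'$ is the coefficient of
$\Gamma(s)$ in $z-z'$. So $P+b_0$ is locally independent of $b_0$ where
$b_0+w<\min(u,b_1)$. By Proposition~\ref{prop:path}, $\pp'-k\theta\ge k$ almost
everywhere on $\{v>w,\ b_0(v)<u-w\}$. Elsewhere $\pp'-k\theta\ge0$.

Put $v'=\min(w,v_1)$ and $b=b(v')$. If $w>0$, then $S$ lies within
$\lessapprox\de^w$ of one of the finitely many zeros of $\gamma$. Hence $\theta=0$
on $[0,v']$, and \eqref{frame2} gives $\de^{b_0}\gamma(S)\in KB_b(S)$ with
$K\lessapprox1$. By \eqref{diff}, the samples in a $(b,v')$-cell realize
$\lessapprox\de^{|b|-b_0}\rho^{-n}$ values of $Z$. This gives
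$\pp(v')-\pp(0)\ge\beta_n-b_0\ge v'$, which is also true if $w=0$. Altogether,
\[
[\pp]-\int k\theta\ge\beta_n-b_0+\min\{b_0,(u-w)_+\}\ge\min(\beta_n,u).
\]
By \eqref{count} and \eqref{orth},
$\lambda^n\#\cZ\,\rho^n\lessapprox\de^{-\ka/4}\max(\rho,\sigma)\|F\|_1$.
Multiplying by $\min(1,\sigma/\rho)^n$ contradicts \eqref{fail}. This completes
the proof of Theorem~\ref{thm:single}.
\end{proof}

\appendix
\section{Necessary conditions}\label{s:nec}

The Wronskian $\det(\gamma,\gamma',\dots,\gamma^{(n-1)})$ is nonzero at some
$s_0\in(-1,1)$. Otherwise an arc of $\gamma$ would lie in a hyperplane. Choose
$\xi$ orthogonal to $\gamma'(s_0),\dots,\gamma^{(n-1)}(s_0)$ with
$\xi\cdot\gamma(s_0)=1$. For $x$ near $[1,2]\gamma(s_0)$ and $t=\xi\cdot x$, we
have $|\xi\cdot(x-t\gamma(s))|\lesssim|s-s_0|^n$. Let $I$ be a short interval
about $s_0$.

As in Stein's example~\cite{Stein}, the function
$f(y)=|\xi\cdot y|^{-1/n}(1+|\log|\xi\cdot y||)^{-1}\mathbf1_{|y|<C}$ lies in
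$L^n$, and $Mf=\infty$ near $\gamma(s_0)$. So $p>n$ is necessary. Now let
$q\le n$, and let $0\le g\le f$ be continuous. Apply \eqref{FS} to the translates
of $g$ by a fine grid in $B(0,1)$. In the limit,
\[
\Big\|\Big(\int_{B(0,1)}Mg(\cdot-y)^q\,dy\Big)^{1/q}\Big\|_p\lesssim\|f\|_q<\infty.
\]
This fails as $g$ increases to $f$. So $q>n$ is necessary.

For $1\le j\le L$, let $f_j$ be $j^{-1/q}$ times the indicator of the unit
neighborhood of $-j\gamma(I)$. These neighborhoods have measure $O(j)$, and they
have bounded overlap because $\gamma(s_0)$ and $\gamma'(s_0)$ are independent. On
$B(0,1)$ we have $Mf_j\gtrsim j^{-1/q}$. If $p\ge2q$, then \eqref{FS} gives
$(\log L)^{1/q}\lesssim(\log L)^{1/p}$, which is false for large $L$.

The examples for Theorem~\ref{thm:weights} follow~\cite{GS1}. If $f$ is the
indicator of the $\de$-neighborhood of $-\gamma(I)$, then $Mf\gtrsim1$ on
$B(0,\de)$. Boundedness gives $\de^{n+\alpha}\lesssim\de^{n-1}$, so
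$\alpha\ge-1$. If $f$ is the indicator of
$\{|y|\le C\de,\ |\xi\cdot y|\le C\de^n\}$, then $Mf\gtrsim\de$ on the
$\de$-neighborhood of $[1,2]\gamma(s_0)$. For $\alpha\ge0$, boundedness gives
$\de^{p+n-1}\lesssim\de^{\alpha+2n-1}$, so $\alpha\le p-n$.

\end{document}
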